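\documentclass[12pt]{amsart}
\usepackage{amssymb}
\makeatletter
\renewcommand{\thesubsection}{\thesection(\@roman\c@subsection)}
\makeatother
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\Sign}{\operatorname{Sign}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\Spinc}{\operatorname{Spin}^c}
\newcommand{\V}{\mathcal V}
\newcommand{\N}{\mathcal N}
\newcommand{\XX}{\mathbf X}
\newcommand{\NN}{\mathbf N}

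\begin{document}
\title[Mod $p$ vanishing and symmetry groups]{Mod $p$ vanishing of spinor Euler classes and symmetry groups of $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a vanishing theorem for the equivariant Euler class of the spinor bundle of an extremal Seiberg-Witten basic class under a smooth $\Z_p$-action. It implies that a smooth pseudofree $\Z_p$-action with at least nine fixed points on a simply connected minimal surface of general type with $p_g\geq3$ preserves an almost complex structure, provided $p\nmid 2K^2$. We also prove that every finite group is the largest finite symmetry group of a closed simply connected smooth $4$-manifold.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This paper asks how far the Seiberg-Witten invariants of a $4$-manifold determine its smooth finite symmetries. Topological symmetries are abundant: every closed simply connected $4$-manifold has locally linear $\Z_p$-actions for all primes $p>3$ \cite{E1}. For smooth actions, a basic constraint is the mod $p$ vanishing theorem of Fang \cite{Fang}, which was generalized by Nakamura \cite{Na} and Baraglia \cite{B1}.

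We first fix notation. Let $X$ be a closed oriented simply connected smooth $4$-manifold. Put $H=H^2(X;\Z)=H_2(X;\Z)$ and
$$
c=2\chi(X)+3\Sign(X),\qquad h=\tfrac12(1+b_+).
$$
We identify a $\Spinc$-structure with its first Chern class $K\in H$. Its virtual dimension is $d(K)=(K^2-c)/4$. Let $G=\Z_p$ act smoothly on $X$, preserving the orientation. If $K$ is $G$-invariant, the action lifts to the spinor bundles $W^\pm$, uniquely up to a character, and the Dirac operator has an index $\sum_jk_j\C_j\in R(G)$.

\begin{Theorem}[\cite{Fang, Na}]\label{thm:Fang}
Suppose $b_+\geq2$ and $G$ acts trivially on $H$. If $2k_j\leq b_+-1$ for all $j$, then $\SW_X(K)\equiv0\bmod p$.
\end{Theorem}

Thus a non-zero invariant forces one multiplicity $k_j$ to be large. For a holomorphic action and the canonical class much more is true: $W^+$ has an invariant nowhere vanishing section, so its equivariant Euler class $c_2^G(W^+)\in H^4_G(X;\Z)$ is zero. We will show that this conclusion holds for a wide class of smooth actions.

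\begin{Definition}\label{def:ext}
Let $\V$ be the set of $G$-invariant classes $Y$ with $\SW_X(Y)\not\equiv0\bmod p$. A class $K\in\V$ is \emph{extremal} if
\begin{enumerate}
\item $Y^2=c$ and $K\cdot Y\leq c$ for all $Y\in\V$;
\item $K$ is a vertex of the convex hull of $\V$;
\item the rational span $T_K$ of $\{Y-K\mid Y\in\V,\ K\cdot Y=c\}$ is orthogonal to $\V$.
\end{enumerate}
\end{Definition}

Let $v$ be a generator of $H^2(BG;\Z)$. Our first main result is the following.

\begin{Theorem}\label{thm:main}
Let $p$ be an odd prime, and let $G=\Z_p$ act smoothly on $X$. Suppose that $b_+\geq7$ and that $X^G$ has at least nine components. Let $K$ be an extremal class, and suppose that some invariant class $\Lambda_1$ orthogonal to $T_K$ has $K\cdot\Lambda_1\not\equiv0\bmod p$. Then the action has a lift to the spinor bundles of $K$ for which
$$
c_2^G(W^+)=\gamma v^2\qquad\text{with }\gamma\in\F_p.
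$$
If $p\nmid K^2$, then $\Lambda_1=K$ is allowed, and $\gamma=0$.
\end{Theorem}

\begin{Remark}
The conclusion says in particular that the product of the two weights of $W^+$ is the same at all fixed points. So there is a condition at every fixed component, whereas Theorem \ref{thm:Fang} gives one inequality.
\end{Remark}

\begin{Corollary}\label{cor:ac}
Let $X$ be a simply connected minimal symplectic $4$-manifold with $b_+\geq7$ and canonical class $K$, and let $p\nmid 2K^2$. Suppose that $G=\Z_p$ acts smoothly, that it preserves $K$, and that $X^G$ has at least nine components.
\begin{enumerate}
\item If the fixed points are isolated, then $G$ preserves an almost complex structure with canonical class $K$.
\item Each fixed surface $F$, suitably oriented, satisfies
$$K\cdot F+F^2\equiv 2g(F)-2\mod 2p.$$
\end{enumerate}
If $X$ is a minimal surface of general type, then $K$ is automatically preserved.
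\end{Corollary}

No compatibility between the action and the symplectic form is assumed. For comparison, \cite{B2} studies the actions on $K3$ which are assumed to preserve an almost complex structure.

Our second main result says that any finite symmetry group can be prescribed, and that this can be done by changing only the smooth structure.

\begin{Theorem}\label{thm:real}
For every finite group $\Gamma$ there are integers $a,b$ with the following property. For every subgroup $\Gamma'\subset\Gamma$, there are infinitely many pairwise non-diffeomorphic smooth manifolds $X$ homeomorphic to $a\CP^2\#\,b\overline{\CP}{}^2$ such that
\begin{enumerate}
\item $\Gamma'$ acts smoothly and freely on $X$, and
\item every finite subgroup of $\operatorname{Diff}(X)$ is isomorphic to a subgroup of $\Gamma'$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Every finite group is the isometry group of a closed hyperbolic manifold of any given dimension \cite{BL}. There the rigidity comes from the fundamental group. Theorem \ref{thm:real} is a simply connected counterpart, and by \cite{E1} it fails for locally linear actions. It answers Chen's question \cite[Question 1.3]{Chen} on how finite symmetries reflect the smooth structure: taking $\Gamma$ to be a symmetric group, all groups of order at most $n$ occur on a single topological manifold. The special case $\Gamma'=1$ is Problem 19 of \cite{E3}. Knot surgery was used earlier by Chen and Kwasik \cite{CK} to exclude particular groups on homotopy $K3$ surfaces.
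\end{Remark}

The proof of Theorem \ref{thm:main} goes as follows. We use $\U(2)$ monopoles with two spinors. Moduli spaces with several spinors are non-compact in general (see \cite{HW}, and \cite{Th} for compact cases on K\"ahler surfaces). We show that a large harmonic perturbation separates off a part which is compact up to bubbling. A circle acts on this part, and its fixed points are pairs of Seiberg-Witten solutions. Localization gives quadratic relations among the equivariant Seiberg-Witten invariants, and the two lowest terms of one relation compute $c_2^G(W^+)$. The use of a circle action on non-abelian monopoles comes from \cite{PT,FL}. The algebraic model of our relation is torus localization on Quot schemes \cite{OP}.

We do not know whether the numerical assumptions of Theorem \ref{thm:main} can be removed, or whether the congruence in Corollary \ref{cor:ac}(2) is an equality.

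The quadratic relation is proved in \S\ref{sec:mono}, and Theorem \ref{thm:main} and Corollary \ref{cor:ac} in \S\ref{sec:proof}. The manifolds of Theorem \ref{thm:real} are constructed in \S\ref{sec:const}, and their symmetries are determined in \S\ref{sec:sym}.

\section{$\U(2)$ monopoles with two spinors}\label{sec:mono}

In this section and the next, $X$ and $G$ are as in Theorem \ref{thm:main}. Note that $b_+$ is odd because $d(K)=0$, so every $d(Y)$ is even. Cohomology has coefficients in $\F_p$ unless we say otherwise.

\subsection{The quadratic relation}

For $q\in\{1,2\}$, put $B=S^{2q+1}/G$ and consider the family $\pi\colon\XX=X\times_GS^{2q+1}\to B$. The even cohomology of $B$ is $\F_p[v]/(v^{q+1})$.

Let $Y$ be an invariant $\Spinc$-structure with a chosen lift. The space of irreducible configurations on the fibers, modulo gauge, is homotopy equivalent to $B\times\CP^\infty$. Let $u$ be the hyperplane class. Integration over the families moduli space gives the invariants
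$$
\sigma_Y(u^n)\in H^{2n-d(Y)}(B),
$$
which are truncations of those in \cite{B1}. Since $b_+>\dim B+1$, they are independent of the perturbation and vanish for all but finitely many $Y$. Changing the lift replaces $u$ by $u+jv$.

The \emph{order} $\nu(Y)$ is the least $j\in\{0,1,2\}$ with $\sigma_Y(u^{j+d(Y)/2})\neq0$ for $q=2$. It is $\infty$ if there is no such $j$. It does not depend on the lift, and $\nu(Y)=0$ if and only if $Y\in\V$. The order of a pair of classes is the sum of their orders.

Fix an equivariant $\Spinc$-structure $W_1$ and equivariant line bundles $\Lambda,\Delta$. Put $W_2=W_1\otimes\Lambda$. A factorization $\Delta=E_1\otimes E_2$ into line bundles on $X$ gives the pair of classes $K_i=c_1(W_i^+\otimes E_i)$. These are all the ordered pairs of $\Spinc$-structures with a certain fixed sum $S$, and any sum of two invariant $\Spinc$-structures can serve as $S$. Put $L=(K_1-K_2)/2$. The \emph{height} of the pair is
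$$
(L+\Lambda)^2=\Delta^2-4c_2(E_1\oplus E_2).
$$
For an invariant pair, choose the factorization equivariantly, and put
\begin{multline*}
\NN=D(W_2\otimes E_1)\,[t+u_1]+\overline{D(W_1\otimes E_2)}\,[t-u_2]\\
+I(E_1\otimes E_2^{-1})\,[t+u_1-u_2].
\end{multline*}
Here $D(\cdot)$ and $I(\cdot)$ are the indices in $R(G)$ of the Dirac operator and of the twisted operator $d^*+d^+$. The symbol $[x]$ is a line bundle with first Chern class $x$, and $t$ is the generator of $H^2(BS^1)$. We expand the inverse Euler class $e(\NN)^{-1}$ in powers of $1/t$.

\begin{Proposition}\label{prop:rel}
Among the invariant pairs with sum $S$ and order at most $q$, let $\mathcal S$ be the set of those of maximal height. There are signs such that, for every $j\geq0$,
$$
\sum_{(K_1,K_2)\in\mathcal S}\pm(\sigma_{K_1}\otimes\sigma_{K_2})\bigl((u_1+u_2)^j\,e(\NN)^{-1}\bigr)
$$
contains no negative power of $t$.
\end{Proposition}

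The rest of this section proves the proposition.

\subsection{A gap in the moduli space}

Fix an invariant metric and invariant $\Spinc$ connections on $W_1,W_2$. Since $b_+$ and $p$ are odd, there is an invariant harmonic self-dual form $\omega\neq0$. We identify self-dual forms with traceless endomorphisms of $W_i^+$ by Clifford multiplication, so that $\omega$ is Hermitian.

A \emph{triple} on a fiber of $\XX$ consists of a Hermitian bundle $E$ of rank $2$ with $c_1(E)=\Delta$, a unitary connection $A$, and $\Phi=(\Phi_1,\Phi_2)$ with $\Phi_i\in\Gamma(W_i^+\otimes E)$. We use $L^6_1$ triples, up to isomorphism. The equations are
\begin{equation}\label{eq:mono}
D_A\Phi_1=0,\qquad D_A\Phi_2=0,\qquad F_A^+=\mu(\Phi)-r\omega,
\end{equation}
where $\mu(\Phi)$ is the part of $\Phi_1\Phi_1^*+\Phi_2\Phi_2^*$ which is traceless in the spinor factor.

A triple is \emph{good} if $\Phi_1\neq0$, $\Phi_2\neq0$, and the components of $\Phi$ span $E$ at some point. Good triples have no automorphisms. A triple is \emph{split} if there is a parallel splitting $E=E_1\oplus E_2$ with $\Phi_i\in\Gamma(W_i^+\otimes E_i)$. A split solution is a pair of perturbed Seiberg-Witten solutions for $K_1$ and $K_2$. The circle acts by multiplying $\Phi_2$. Among good triples it fixes the split ones and acts freely on the others.

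\begin{Lemma}\label{lem:gap}
Let $r$ be large and put $R=r^{3/2}$. Every solution with $\|\Phi\|_{L^2}^2\leq R$ is good and has $\|\Phi\|_{L^2}^2<R$. Every split solution has $\|\Phi\|_{L^2}^2\leq R$.
\end{Lemma}

\begin{proof}
Put $\rho=\|\Phi\|^2_{L^2}$. We have $\langle\mu\Phi,\Phi\rangle=|\mu|^2$. Since $\omega$ is closed, $\int\langle F_A^+,\omega\rangle$ depends only on $\Delta$. The Weitzenb\"ock formula therefore gives
\begin{equation}\label{eq:energy}
\|\nabla_A\Phi\|_{L^2}^2+\|\mu(\Phi)-r\omega\|_{L^2}^2\leq C(\rho+r),
\end{equation}
with $C$ independent of $r$ and $c_2(E)$.

At a point where $\omega\neq0$, write $\omega=\operatorname{diag}(\lambda,-\lambda)$ with $\lambda>0$. Correspondingly write $\Phi=(\alpha,\beta)$ with $\alpha,\beta\in\operatorname{Hom}(\C^2,E)$. Suppose $|\mu-r\omega|\leq r\lambda/2$ at this point. Then
$$
\|\alpha\alpha^*-\beta\beta^*-2r\lambda\|\leq r\lambda,\qquad \|\alpha\beta^*\|\leq r\lambda/2.
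$$
Hence $\alpha$ is invertible and $\|\alpha^{-1}\|^2\leq(r\lambda)^{-1}$. It follows that $\|\beta\|^2\leq r\lambda/4$ and $\|\alpha\|^2\leq4r\lambda$. So the triple is good and $|\Phi|^2\leq Cr$ at this point.

Let $\Omega$ be the set of all other points. If $\rho\leq R$, then \eqref{eq:energy} gives $\int_\Omega|\omega|^2\leq Cr^{-1/2}$. As $\omega\neq0$ almost everywhere, $\operatorname{vol}\Omega\to0$ uniformly when $r\to\infty$. In particular the solution is good. By \eqref{eq:energy} and the inequalities of Kato and Sobolev,
$$
\rho\leq Cr+(\operatorname{vol}\Omega)^{1/2}\|\Phi\|_{L^4}^2\leq Cr+C(\operatorname{vol}\Omega)^{1/2}(\rho+r).
$$
Thus $\rho\leq C'r<R$ for large $r$. Finally, a split triple has $|\mu|^2\geq|\Phi|^4/4$, so \eqref{eq:energy} gives $\rho\leq C'r$ directly.
\end{proof}

Fix such an $r$. From now on we consider only bundles with $c_2(E)\leq\kappa$, where $\kappa$ is the value of $c_2(E_1\oplus E_2)$ for the pairs in $\mathcal S$.

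\subsection{Perturbations}

Let $Q_A=(1+\nabla_A^*\nabla_A)^{-1}$, acting on sections of $E$. We define \emph{words of type $i$}, which are expressions assigning a section of $E$ to each triple. The first ones are $Q_A^2\langle\Phi_i,\phi\rangle$, where $\phi$ is a smooth section of $W_i^+$ over $\XX$. If $\Psi$ is a word of type $i$, then so are
\begin{itemize}
\item $f\Psi$, for a smooth function $f$ on $\XX$;
\item $Q_A\Psi$;
\item $\langle\Psi,\Psi'\rangle\Psi''$, for words $\Psi',\Psi''$ of a common type.
\end{itemize}
Words of type $i$ have the same weight as $\Phi_i$ under the circle. By Kato's inequality, $|Q_A\Psi|\leq(1+d^*d)^{-1}|\Psi|$. So each word is bounded in $L^\infty$ and $L^2_1$ by a polynomial in $\|\Phi\|_{L^2}$, uniformly in $A$.

\begin{Lemma}\label{lem:words}
For a good triple, the words of type $i$ span a parallel subbundle $E_i$ at every point. Either $E_1=E_2=E$, or the triple is split with summands $E_1,E_2$.
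\end{Lemma}

\begin{proof}
Consider the orthogonal projection onto the $L^2$-closed span of the words of type $i$. It commutes with multiplication by functions and with $Q_A$. Hence it is a bundle endomorphism commuting with $[\nabla_A^*\nabla_A,f]$ for all $f$, and so it is parallel. Its image $E_i$ contains the components of $\Phi_i$.

Linear combinations of words are dense in $L^6(E_i)$. After applying $Q_A$ they are dense in $L^6_2(E_i)\subset C^0$, so words span every fiber. If $E_1\perp E_2$, the triple is split. Otherwise the cubic words show $E_1\subset E_2$ and $E_2\subset E_1$, and goodness gives $E_1=E_2=E$.
\end{proof}

We perturb the $i$-th Dirac equation by terms $\Theta\otimes\Psi$, where $\Psi$ has type $i$ and $\Theta$ is a section of $W_i^-$ over $\XX$. We perturb the curvature equation by terms $\xi\otimes(\Psi\Psi'^*-\Psi'\Psi^*)$, where $\Psi,\Psi'$ have the same type and $\xi$ is a fiberwise self-dual form. All these terms are equivariant.

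Take a countable dense family of such terms. Let $\mathcal P$ be the Banach space of their sums with coefficients in a weighted $\ell^1$ space. The weights are chosen so that the bounds above, and all derivatives on bounded sets of triples, are summable. By Lemma \ref{lem:words}, the values of these perturbations at a good non-split triple are dense in the $L^6$ target of the equations. At a good split triple they are dense in the target of the two abelian equations. So the Sard-Smale theorem applies to both kinds of solutions.

\begin{Lemma}\label{lem:cpt}
Take a sequence of solutions with $\|\Phi\|_{L^2}$ bounded and with perturbations converging in $\mathcal P$. A subsequence converges, away from finitely many points and up to isomorphism, to a solution whose $c_2$ is not larger. If $c_2$ does not drop, the convergence holds everywhere.
\end{Lemma}

\begin{proof}
The perturbation terms are bounded in $L^\infty$. Test the Weitzenb\"ock formula against $|\Phi|^{2k}\Phi$. The curvature term is at least $-C|\Phi|^{2k+2}$, because $\langle\mu\Phi,\Phi\rangle\geq0$. The term coming from the perturbed Dirac equation is at most $C\int|\nabla_A(|\Phi|^{2k}\Phi)|$. Moser iteration bounds $\Phi$ in $L^\infty$ and $L^2_1$. Therefore $F_A^+$ is bounded in $L^\infty$.

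Now Uhlenbeck's compactness and removable singularity theorems \cite{Uh} apply, as they do for the non-local perturbations of \cite[\S3]{Kr}. The words converge to the words of the limit. Indeed, a bounded $L^2_1$ solution of $(1+\nabla_A^*\nabla_A)\Psi=\Psi'$ on the complement of a finite set equals $Q_A\Psi'$. Thus the limit solves the perturbed equations, and the remaining assertions follow from the usual elliptic estimates.
\end{proof}

For a finite dimensional affine subspace $P\subset\mathcal P$, let $\N$ be the set of good solutions with perturbation in $P$, on all fibers and with all $c_2\leq\kappa$. We give it the topology of the convergence in Lemma \ref{lem:cpt}. \emph{The bubble points are not recorded.}

This topology is metrizable. By Lemma \ref{lem:words}, a good triple is determined by the integrals of $\langle\Psi,\Psi'\rangle$, $\langle\nabla_A\Psi,\Psi'\rangle$ and $\langle\Phi_i,\Psi\rangle$ against countably many test sections. These integrals are continuous, and so are $\|\Phi_i\|_{L^2}$ and $\|\Phi\wedge\Phi\|_{L^2}$, which detect goodness. By Lemma \ref{lem:cpt}, $\N$ is locally compact. By compactness, the first assertion of Lemma \ref{lem:gap} remains true for perturbations in a small ball $\mathcal D\subset\mathcal P$ about $0$.

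The determinant connections converge without bubbling. So the isomorphisms $\det E\cong\Delta$ which put $\det A$ in Coulomb gauge form an equivariant circle bundle over $\N$. From its Chern class and $t$ we obtain a class $s\in H^2_{S^1}(\N)$ which restricts to $u_1+u_2$ on the split solutions of each invariant pair.

\subsection{Proof of Proposition \ref{prop:rel}}

We first choose $P$. For a generic $\eta_1\in\mathcal D$, the split solutions with $\|\Phi\|_{L^2}^2<R$ form closed manifolds $M(K_1,K_2)$, almost all empty. By Lemma \ref{lem:gap}, each is cobordant to the fiber product of the two families moduli spaces.

Consider an invariant pair of order greater than $q$. The space of its good split triples is homotopy equivalent to $B\times\CP^\infty\times\CP^\infty$. All products $\sigma_{K_1}(u^a)\sigma_{K_2}(u^b)$ vanish, so $M(K_1,K_2)$ bounds a finite mod $p$ chain in this space. By Lemma \ref{lem:words}, finitely many words $\Psi_k$ of type $i$ span $E_i$ everywhere, for all triples in the chain.

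Each such triple becomes a solution if we add to $\eta_1$ a suitable perturbation built from these words. For example, an error $\psi$ in the $i$-th Dirac equation is cancelled by $\Theta_k=-\langle\psi,\Psi_k\rangle/\sum_l|\Psi_l|^2$. The curvature equations are treated in the same way. These coefficients vary continuously and vanish on $M(K_1,K_2)$, and the abelian equations are submersive in them. By the implicit function theorem we may approximate them inside a finite dimensional subspace $P_0\subset\mathcal P$. Then $M(K_1,K_2)$ bounds in the regular part of the space of split solutions over $\eta_1+P_0$.

Choose one $P_0$ which works for all these pairs. The property persists when $\eta_1$ is replaced by a nearby generic $\eta_0$. Put $P=\eta_0+P_0$, and redefine $M(K_1,K_2)$ using $\eta_0$.

The fixed set $\mathcal F\subset\N$ is now a disjoint union of manifolds, indexed by the $G$-orbits of pairs. The quotient $(\N\setminus\mathcal F)/S^1$ is stratified by manifolds, indexed by $c_2$. Let $n$ be the dimension of the stratum $c_2=\kappa$. Lowering $c_2$ by one lowers the dimension by $8-2\cdot2=4$. All these manifolds are orientable, by \cite{DK} and because $H^1(B;\Z/2)=0$. Hence integration over the top stratum is defined on $H^n_c((\N\setminus\mathcal F)/S^1)$, in \v Cech cohomology with compact supports. Composing it with the connecting homomorphism gives
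$$
\operatorname{Res}\colon H^{n-1}_{S^1,c}(\mathcal F)\to H^n_{S^1,c}(\N\setminus\mathcal F)=H^n_c((\N\setminus\mathcal F)/S^1)\to\F_p .
$$
By exactness, $\operatorname{Res}$ vanishes on classes which extend to $\N$.

The open subset of $\N$ over $P\cap\mathcal D$ defined by $\|\Phi\|_{L^2}^2<R$ is proper over $P\cap\mathcal D$. Pull back the compactly supported generator of $P\cap\mathcal D$ and extend it by zero. This gives a class $\tau\in H^*_{S^1,c}(\N)$, whose restriction to $\mathcal F$ is Poincar\'e dual to the manifolds $M(K_1,K_2)$. For $\beta\in H^{\rm odd}(B)$ and $j,k\geq0$, put $y=\tau\beta s^jt^k$. Then $\operatorname{Res}(y|_{\mathcal F})=0$ whenever the degree is $n-1$.

For a non-invariant pair, the component of $\mathcal F$ maps to $B$ through $S^{2q+1}$, so $\beta$ restricts to zero. For an invariant pair of order greater than $q$, the class $\tau$ restricts to zero by the choice of $P$. Only the pairs in $\mathcal S$ remain. They have $c_2=\kappa$, so there is no bubbling near them.

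Near $M=M(K_1,K_2)$, the moduli space over $\eta_0$ has the usual equivariant Kuranishi model (compare \cite{FL}). It is the zero set of a section of an obstruction bundle $O$ over a neighborhood of $M$ in a vector bundle $V$. The normal directions are the spinors in $W_2\otimes E_1$ and $W_1\otimes E_2$ and the off-diagonal part of the connection. Their weights are $1$, $-1$ and $1$, so $[V]-[O]=\NN$. The link is cut out of $\mathbb P(V)$ by $O$. Its contribution to $\operatorname{Res}$ is therefore the coefficient of $t^{-1}$ in
$$
\pm\int_M\beta\,(u_1+u_2)^j\,t^k\,e(\NN)^{-1}.
$$
The sum of these contributions is zero for all $\beta$ and $k$. Poincar\'e duality on $B$ gives the proposition. \qed

\section{Proof of the vanishing theorem}\label{sec:proof}

All classes in this section lie in $H^G$. Write $T=T_K$, and put
$$
\iota(Z)=h+\tfrac12(Z^2-K\cdot Z).
$$

\subsection{The leading term of the relation}

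\begin{Lemma}\label{lem:vary}
Given $Z_0,Y_1,Y_2$, the function $\iota$ takes every value modulo any power of $p$ on $Z_0+\{Y_1,Y_2\}^\perp$.
\end{Lemma}

\begin{proof}
By Tate duality, the intersection form on $H^G/p$ has rank $\dim\hat H^0(G;H)$. By \cite{E2} this is $b_0(X^G)+b_2(X^G)-2\geq7$. So the form on $\{Y_1,Y_2\}^\perp$ has rank at least $3$ modulo $p$, and it splits off a hyperbolic plane over the $p$-adic integers. On that plane $\iota$ is surjective, by completing the square.
\end{proof}

\begin{Lemma}\label{lem:lead}
Let $\nu(Y)=q\in\{1,2\}$, $L=(Y-K)/2$ and $\Lambda\cdot L\geq0$. Put
$$
n=q+d(Y)/2,\qquad M=q+K\cdot L-\Lambda\cdot L.
$$
Suppose that all pairs with sum $Y+K$ and order at most $q$, other than $(Y,K)$ and $(K,Y)$, have height less than $(L+\Lambda)^2$. Then
$$
\binom{\iota(L+\Lambda)}k+\epsilon(-1)^k\binom{\iota(L-\Lambda)}k\equiv0\mod p
$$
for all $k\geq0$ with $n-M<k\leq n$. Here $\epsilon=0$ if $\Lambda\cdot L>0$, and $\epsilon=\pm1$ is independent of $k$ if $\Lambda\cdot L=0$.
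\end{Lemma}

\begin{proof}
The set $\mathcal S$ consists of $(Y,K)$, together with $(K,Y)$ if $\Lambda\cdot L=0$. For any pair, the three indices in $\NN$ have ranks
$$
h+\tfrac12d(K_1+2\Lambda),\qquad h+\tfrac12d(K_2-2\Lambda),\qquad -2h-\bigl(\tfrac12(K_1-K_2)+\Lambda\bigr)^2 .
$$
For $(Y,K)$, the monomial $v^iu_1^au_2^b$ contributes to the relation only if $(i,a,b)=(0,n,0)$. At $v=u_2=0$, the ranks above give
$$
e(\NN)^{-1}=t^{n-M}(1+u_1/t)^{\iota(L+\Lambda)}.
$$
Similarly, for $(K,Y)$ with $\Lambda\cdot L=0$, we get $t^{n-M}(1-u_2/t)^{\iota(L-\Lambda)}$ at $v=u_1=0$. Apply Proposition \ref{prop:rel} with $j=n-k$. The resulting power of $t$ is $n-M-k<0$, and $\sigma_Y(u^n)\sigma_K(1)\neq0$.
\end{proof}

\subsection{Classes of order at most two}

There are finitely many classes of order at most $2$. Choose a linear function $\xi$ which is injective on them, which is a small perturbation of $Y\mapsto K\cdot Y$, and which attains its maximum on $\V$ at $K$. This is possible by Definition \ref{def:ext}.

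\begin{Lemma}\label{lem:half}
If $\nu(Y)\leq2$, then $K\cdot Y\leq c$.
\end{Lemma}

\begin{proof}
We use induction on the order $q$, the case $q=0$ being an assumption. Let $Y$ maximize $\xi$ among classes of order at most $q$, and suppose $K\cdot Y>c$. Then $\nu(Y)=q$. A pair with sum $Y+K$ cannot have both orders less than $q$. So if its order is at most $q$, one member lies in $\V$. By the maximality of $Y$ and $K$, the pair is $\{Y,K\}$.

By Lemma \ref{lem:vary}, choose $\Lambda\in K+L^\perp$ with $\iota(L+\Lambda)\equiv n$ modulo a high power of $p$. Then $\Lambda\cdot L=K\cdot L>0$ and $M=q$. Lemma \ref{lem:lead} with $k=n$ gives $1\equiv0$.
\end{proof}

Let $\V_K=\{Y\in\V\mid K\cdot Y=c\}=\V\cap(K+T)$. By Definition \ref{def:ext}(3), every vertex of the convex hull of $\V_K$ is extremal. So Lemma \ref{lem:half}, whose proof does not use $\Lambda_1$, gives $K'\cdot Y\leq c$ for all $K'\in\V_K$. Put
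$$
\mathcal A=K+(\Q K+T)^\perp=\{Y\mid K'\cdot Y=c\text{ for all }K'\in\V_K\}.
$$
It follows that if a pair of order at most $2$ has its sum in $K+\mathcal A$, then both members lie in $\mathcal A$. Note that $d$ is constant on each coset of $T$ in $\mathcal A$, and is zero on $K+T$.

\begin{Lemma}\label{lem:face}
\begin{enumerate}
\item The class $K$ maximizes $\xi$ among the classes of order at most $1$ in $K+T$.
\item If $p\nmid c$, every class of order $1$ in $\mathcal A\setminus(K+T)$ has $d<0$.
\item If $p\nmid c$, then $K$ maximizes $\xi$ among the classes of order at most $2$ in $K+T$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose (1) or (2) fails. Then there is a class $Y\in\mathcal A$ with $\nu(Y)=1$ and $d(Y)\geq0$ which maximizes $\xi$ among the classes of order at most $1$ in $Y+T$. A pair with sum $Y+K$ and order at most $1$ has one member in $\V_K$ and the other in $Y+T$. So it is $\{Y,K\}$.

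There is a class orthogonal to $L$ whose product with $K$ is prime to $p$, namely $\Lambda_1$ in case (1) and $K$ in case (2). By Lemma \ref{lem:vary} we can choose $\Lambda\perp L$ with $K\cdot\Lambda\equiv-1$ and $\iota(L+\Lambda)\equiv n$ modulo a high power of $p$. Then $\iota(L-\Lambda)=\iota(L+\Lambda)+K\cdot\Lambda\equiv n-1$. Since $n\geq1$ and $M=1$, Lemma \ref{lem:lead} with $k=n$ gives $1\equiv0$.

Now let $p\nmid c$. Consider a pair of order at most $2$ with sum in $2K+T$, whose members are not in $K+T$. Both members have order $1$, so they have $d<0$ by (2). Half their difference is a class $L'$ with $K\cdot L'=0$ and $L'^2=4d<0$. Hence
\begin{equation}\label{eq:low}
\text{for $\Lambda\in\Z K$, such a pair has height less than $\Lambda^2$.}
\end{equation}

Suppose (3) fails, and let $Y$ be the maximizer. By (1), $\nu(Y)=2$, and $\{Y,K\}$ is the only pair in $K+T$ with sum $Y+K$ and order at most $2$. By \eqref{eq:low}, Lemma \ref{lem:lead} applies with $\Lambda=K$ and $n=M=2$. Put $a=\iota(L+K)$ and $b=\iota(L-K)=a+c$. We obtain
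$$
a\equiv\epsilon b,\qquad \binom a2+\epsilon\binom b2\equiv0 .
$$
If $\epsilon=1$, then $c\equiv0$. If $\epsilon=-1$, the second congruence gives $a\equiv0$, and again $c\equiv0$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Since $\sigma_K(1)\neq0$, we can choose the lift $W$ of $K$ so that $\sigma_K(u)=0$. For an equivariant line bundle $\Lambda$, consider the pair $(K,K)$ with $W_1=W$, $E_1$ trivial and $E_2=\Lambda^{-1}$.

The conjugate of $W^+$ is $W^+\otimes(\det W^+)^{-1}$. The operator $d^*+d^+$ has index opposite to that of the Dirac operator twisted by $W^{+*}$. So at $u_1=u_2=0$ the class $\NN$ equals $\NN_\Lambda[t]$, where
$$
\NN_\Lambda=\pi_!\bigl(\Lambda\otimes\lambda_{-1}(W^{+*})\bigr)
$$
has rank zero. Here $\pi_!$ is the families index for $W$.

The class $(\Lambda-1)^q\lambda_{-1}(W^{+*})$ is represented by a closed $1$-manifold in $\XX$, dual to $\pm c_1(\Lambda)^qc_2(W^+)$. Its direct image is represented by the image of that $1$-manifold in $B$. Since $q\leq2$, we get
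\begin{equation}\label{eq:chern}
c_q\bigl(\pi_!((\Lambda-1)^q\lambda_{-1}(W^{+*}))\bigr)=\pm\pi_*\bigl(c_1(\Lambda)^qc_2(W^+)\bigr).
\end{equation}

Take $q=1$. By Lemma \ref{lem:face}(1), $(K,K)$ is the only pair with sum $2K$ and order at most $1$. The coefficient of $t^{-1}$ in Proposition \ref{prop:rel} with $j=0$ gives $c_1(\NN_\Lambda)=0$ for every $\Lambda$. By \eqref{eq:chern},
\begin{equation}\label{eq:first}
\pi_*\bigl(c_1(\Lambda)\,c_2^G(W^+)\bigr)=0\in H^2(G;\Z).
\end{equation}
The group $H^4_G(X;\Z)$ is filtered with quotients contained in $H^4(X)$ and $H^2(G;H)$, followed by $H^4(G;\Z)$. The first component of $c_2^G(W^+)$ is $d(K)=0$. By \eqref{eq:first}, the second pairs trivially with $H^G$, and so it vanishes by Tate duality. Thus $c_2^G(W^+)=\gamma v^2$.

Now let $p\nmid c$ and $q=2$. Let $\Lambda$ be a power of $\det W^+$. By Lemma \ref{lem:face}(3) and \eqref{eq:low}, $\mathcal S=\{(K,K)\}$. Modulo $v$,
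$$
e(\NN)^{-1}=1+\bigl(\iota(\Lambda)u_1-\iota(-\Lambda)u_2\bigr)t^{-1}+\cdots .
$$
The coefficient of $t^{-1}$ in the relation with $j=1$ gives $(K\cdot\Lambda)\,\sigma_K(u^2)=0$. Hence $\sigma_K(u^2)=0$. The coefficient of $t^{-2}$ in the relation with $j=0$ then gives $c_2(\NN_\Lambda)=0$. Applying this to $\Lambda=(\det W^+)^i$ for $i=0,1,2$, we find that the left side of \eqref{eq:chern} vanishes for $\Lambda=\det W^+$. The right side is $\pm c\gamma v^2$. Therefore $\gamma=0$. \qed

\subsection{Proof of Corollary \ref{cor:ac}}

We use Taubes' theorems \cite{T1,T2}. They give $\SW_X(K)=\pm1$, and every basic class $K-2D$ has square $c$. Moreover $D$ and $K-D$ are represented by pseudoholomorphic curves for a generic compatible almost complex structure, or are zero. As $X$ is minimal, the components of these curves have non-negative square. So any two such classes have non-negative product.

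In particular $K\cdot D\geq0$. If $K\cdot D=0$ and $K-2D'$ is basic, then $D\cdot D'\geq0$ and $D\cdot(K-D')\geq0$, whence $D\cdot D'=0$. Finally, $K$ is the unique basic class of maximal symplectic area. Thus $K$ is extremal, and $c_2^G(W^+)=0$ for a suitable lift.

So $W^+$ has a weight zero at each fixed point. If the fixed points are isolated, choose an invariant unit section of $W^+$ near them. The obstruction to extending it over the free part of the quotient is $c_2(W^+)[X]/p=0$. An invariant unit section gives an invariant almost complex structure with first Chern class $K$, and its conjugate proves (1).

Along a fixed surface $F$, suitably oriented, $W^+=M\oplus(M\otimes TF\otimes N_F)$, where the line bundle $M$ has weight zero and the other summand does not. The vanishing of $c_2^G(W^+)$ gives $\deg M\equiv0\bmod p$. Since $K\cdot F=2\deg M+2-2g(F)+F^2$, reversing the orientation of $F$ proves (2).

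A minimal surface of general type has only the basic classes $\pm K$ \cite{Wi}, so an action of odd order preserves $K$. \qed

\section{Construction of the manifolds}\label{sec:const}

We want a manifold whose basic classes detect almost all of its homology. We build it from blocks containing many disjoint tori.

\subsection{Building blocks}

Fix $m\in\{3,5\}$. Put $k=m+3$ and $g_i=(m+1)/2+m(i-1)$ for $1\leq i\leq k$.

Let $Z$ be the blow-up of $\CP^2$ at $k$ points, no three collinear, with the standard classes $\ell,e_1,\dots,e_k$. Let $\pi_i\colon Z\to\CP^1$ be the projection from the $i$-th point. Choose generic fibers $F_i=\pi_i^{-1}(o_i)$. They are spheres in the classes $\ell-e_i$, and they meet pairwise once. The complement $Z\setminus\bigcup F_i$ is simply connected. Indeed, the fundamental group of the complement of $k$ generic lines is abelian and generated by meridians, and $e_i$ kills the $i$-th meridian.

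Let $\Sigma_i$ be a closed surface of genus $g_i$ with an area form $\omega_i$. Let $S_i\subset\Sigma_i$ be the complement of an open disk. Choose a smooth map $q_i\colon\Sigma_i\to\CP^1$ which collapses $S_i$ to $o_i$ and is an orientation-preserving diffeomorphism elsewhere. Put
$$
Z'=\{(z,y_1,\dots,y_k)\in Z\times\textstyle\prod\Sigma_i\mid\pi_i(z)=q_i(y_i)\text{ for all }i\}.
$$
This is a smooth $4$-manifold, and $\sum\omega_i$ is a symplectic form on it. Over $Z\setminus\bigcup F_i$ it is a positive $(1,1)$-form, because $(\pi_1,\dots,\pi_k)$ is an immersion. Over $F_i$ the tangent space is $T\Sigma_i\oplus TF_i$ or $T\Sigma_i\oplus T\Sigma_j$, and the form is a sum of two area forms.

The manifold $Z'$ is the union of $Z\setminus\bigcup F_i$, the products $S_i\times F_i^\circ$, and the products $S_i\times S_j$. Here $F_i^\circ$ is a sphere with $k-1$ holes.

Write each $S_i$ as a boundary sum of once-punctured tori, which we call \emph{handles}. A handle $P$ has standard curves $\alpha_P,\beta_P$. For the first two handles of a surface we also write $\alpha_1,\beta_1,\alpha_2,\beta_2$, and we denote the first handle of $S_i$ by $P_i$. On each $S_i$, let $\varphi$ be the product over all handles of the Dehn twists $\tau_{\alpha_P}\tau_{\beta_P}$. The relations $\varphi(x)=x$ kill the fundamental group of each handle, since $\varphi$ is there the monodromy of the trefoil. Let $\delta$ be a curve which bounds a pair of pants with $\alpha_1$ and $\alpha_2$. We take all twists to be area-preserving and supported in the interior.

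In each product $S_i\times S_j$ we call one factor the base and the other the fiber. In $S_i\times S_{i+1}$, with indices modulo $k$, the base is $S_i$. In the other products the base has the smaller index. Replace each product by the flat bundle with the following monodromy.
\begin{itemize}
\item In $S_i\times S_{i+1}$, over the handle $P_i$, the monodromy is $\varphi$ along $\beta_{P_i}$ and trivial along $\alpha_{P_i}$.
\item Over every other handle $P$ of a base, it is $\tau_\delta$ along $\alpha_P$ and trivial along $\beta_P$. We call the part of the bundle over such a handle a \emph{region}.
\end{itemize}
The result is a symplectic manifold $X_m$. These modifications are Luttinger surgeries \cite{ADK}.

There are more than $80$ regions. Let $R$ be a region with base $P$ and fiber $S$. Every non-separating curve $\gamma\subset S$ gives a Lagrangian torus $\gamma\times\beta_P$. Finitely many such tori can be made disjoint by using parallel copies of $\beta_P$, which we call \emph{levels}. We take the levels in an annulus over which the bundle is a product. Let $V_R\subset H_2(X_m)$ be the span of these tori.

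The next lemma uses a commutator argument of the kind found in \cite{BK}.

\begin{Lemma}\label{lem:pi1}
The manifold $X_m$ is simply connected, and so is the complement of any one torus $\gamma\times\beta_P$. In the complement of finitely many such tori at distinct levels, the push-off of each $\beta_P$ to a nearby level is null-homotopic.
\end{Lemma}

\begin{proof}
Work in the complement of the tori. Since $Z\setminus\bigcup F_i$ is simply connected, all the copies $S_i\times\{{\rm pt}\}$ with ${\rm pt}\in F_i^\circ$ define the same subgroup $\Pi_i$ of the fundamental group.

Conjugation by $\beta_{P_1}$ acts on $\Pi_2$ as $\varphi$. It acts trivially on $\Pi_3$, because $P_1$ is the base of a region with fiber $S_3$. The group $\pi_1(P_2)$ normalizes $\Pi_3$. It follows that $x$ and $\varphi(x)$ act on $\Pi_3$ in the same way, for every $x\in\pi_1(P_2)$. Hence $\pi_1(P_2)$ acts trivially on $\Pi_3$. But $\beta_{P_2}$ acts on $\Pi_3$ as $\varphi$, so $\Pi_3=1$. Then $\beta_{P_3}=1$ gives $\Pi_4=1$. Continuing cyclically, every $\Pi_i$ is trivial.

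By van Kampen's theorem the $\Pi_i$ generate $\pi_1(X_m)$. A push-off of $\beta_P$ slides, within its level, to the boundary of the fiber, so it lies in some $\Pi_i$. The meridian of a single torus is a product of two loops lying in fibers on either side of it. Both can be moved to the boundary of the base without crossing its level.
\end{proof}

A generic line, a generic fiber of $\pi_i$, and $e_i$ have preimages in $Z'$ which are symplectic surfaces of positive genus. They are disjoint from the products $S_i\times S_j$, and so they persist in $X_m$. The preimages of the line and the $e_i$ span a unimodular lattice $I\cong H_2(Z)$. By the adjunction formula, the canonical class $A$ of $X_m$ has $I$-component
\begin{equation}\label{eq:AI}
A^I=K_Z+2\sum g_i(\ell-e_i)=m\ell+\sum(2g_i-1)(\ell-e_i).
\end{equation}
Since $m$ divides each $2g_i-1$, the divisibility of $A^I$ is exactly $m$.

The class $A^I$ lies in the interior of the chamber bounded by the mirrors of $e_i-e_{i+1}$, $e_1$ and $\ell-e_{k-2}-e_{k-1}-e_k$. As $k\leq9$, this chamber is a fundamental domain for the isometries of $I$ which preserve the positive cone \cite{Vi}. Thus
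\begin{equation}\label{eq:rigid}
\text{no non-trivial isometry of $I$ fixes $A^I$.}
\end{equation}

\begin{Lemma}\label{lem:block}
Each $V_R$ is isomorphic to the first homology of its fiber. The sum $\bigoplus V_R$ is a primitive isotropic sublattice of half rank in $I^\perp$. We have $A=A^I+\sum A_R$ with $A_R\in V_R$. For each $R$ there is a class $D_R$ which is orthogonal to $\beta_2\times\beta_P\in V_R$ and to all other $V_{R'}$, and which satisfies $A_R\cdot D_R\equiv\pm1\bmod m$.
\end{Lemma}

\begin{proof}
Let $R$ have base $P$ and fiber $S=S_j$, and let $x\in H_1(S)$. Transporting $x$ around $\alpha_P$ sweeps out a chain with boundary $\tau_\delta x-x$. As $\varphi-1$ is invertible on $H_1(S)$, we can close it up by transporting another class around $\beta_{P_{j-1}}$. The resulting cycle $D(x)$ meets $\gamma\times\beta_P$ in $\pm\gamma\cdot x$, and it misses the tori of the other regions.

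So the $V_R$ are independent and their sum is primitive. Its rank is $r=2\sum_{i<j}g_ig_j-2\sum g_i$. On the other hand,
$$
\chi(X_m)=\chi(Z)-4\sum g_i+4\sum_{i<j}g_ig_j,
$$
so $b_2(X_m)=\rank I+2r$. The class $A$ vanishes on Lagrangian tori, which gives its decomposition.

Put $D_R=D(\beta_1)$. It lies in an $S$-bundle over a graph, on which $-A$ is the Euler class of the vertical tangent bundle. Frame $S$ so that all the curves $\alpha,\beta$ have winding number zero. This framing is preserved by $\varphi$ up to homotopy. The curve $\delta$ has winding number $\pm1$ by the Poincar\'e-Hopf theorem, so $\tau_\delta$ changes the winding number of $\beta_1$ by $\pm1$. Hence $A\cdot D_R=\pm1$. Since $m$ divides $A^I$, the lemma follows.
\end{proof}

\subsection{An equivariant fiber sum}

Let $\Gamma$ act freely, preserving the orientation, on a closed surface $\Sigma$ of genus at least $2$. The action on $H_1(\Sigma)$ is faithful. A loop $\gamma$ in $\Sigma$ has a graph in $\Sigma\times S^1$. Choose finitely many generic loops with two properties: their graphs normally generate $\pi_1(\Sigma\times S^1)$, and their homology classes have trivial stabilizers in $\Gamma$. For instance, take $\gamma_0,\gamma_0^2$ and the $\gamma_0x_i$, where the $x_i$ generate $\pi_1(\Sigma)$ and $[\gamma_0]$ is generic. Adding loops if necessary, label a positive even number of them by $m=3$, and the others, also a positive even number, by $m=5$.

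The $\Gamma$-translates of the graphs form a link with $N$ components, which $\Gamma$ permutes freely. Let $M$ be its exterior and put $C=M\times S^1$. Each link component gives a symplectic torus in $\Sigma\times T^2$, and these tori have equal areas.

In $X_3$ and in $X_5$, fix a region $R_0$ and the torus $\beta_2\times\beta_P$ in it. Form, equivariantly, the fiber sum $X'$ of $\Sigma\times T^2$ with a copy of $X_m$ at each link component, according to its label. We match the product framing of the torus in $X_m$ with a framing of the link component. Then $\Gamma$ acts freely on $X'$. By Lemma \ref{lem:pi1}, $X'$ is simply connected. Its signature is negative, with $|\Sign(X')|\leq7N$. The number $h=(\chi+\Sign)/4$ is additive under these sums, so it is even.

Index the blocks by $j$, and write $I_j$, $V_{j,R}$, $A_j$, $A_{j,R}$, $D_{j,R}$ for their classes. These classes are orthogonal to the gluing torus. We lift them equivariantly to its complement, and so to $H=H_2(X')$. Let $t_j\in V_{j,R_0}$ be the class of the gluing torus.

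The blocks minus the gluing tori have $H_1=0$, so $H_2(C)$ injects into $H$ by the Mayer-Vietoris sequence. Put $T_C=H_2(C;\Q)$. The map $H_1(\partial M)\to H_1(M)$ is onto, so $b_1(M)=N$. Therefore $T_C$ has dimension $2N-1$ and is spanned by tori in the boundary $3$-tori of $C$. The classes $D_{j,R}$ are orthogonal to $T_C$.

Let $T$ be the rational span of $T_C$ and all the $V_{j,R}$. It is isotropic. By Lemma \ref{lem:block}, each block of rank $r$ contributes $r-1$ dimensions to $T/T_C$. Comparing with $\chi(X')=\sum_j\chi(X_{m_j})$, we find
\begin{equation}\label{eq:perp}
(H\cap T^\perp)/(H\cap T)=\textstyle\bigoplus_jI_j .
\end{equation}

\begin{Lemma}\label{lem:basic}
Every basic class of $X'$ is congruent modulo $T_C$ to $\sum\epsilon_jA_j$ for some signs $\epsilon_j$. Every choice of signs occurs for a class with invariant $\pm1$.
\end{Lemma}

\begin{proof}
Fix the signs. On the $j$-th block, take $\epsilon_j$ times the symplectic form, and add a small closed form $\theta_j$ which makes the gluing torus symplectic of area $\eta>0$. The class $[\theta_j]$ is arbitrary apart from being small and having $\theta_j(t_j)=\eta$. Scale $\Sigma\times T^2$ accordingly. By \cite{Go}, $X'$ has a symplectic form with canonical class $K_\epsilon\equiv\sum\epsilon_jA_j$ modulo $T_C$. By \cite{T1,T2}, $\SW(K_\epsilon)=\pm1$, all basic classes have square $\sum A_j^2$, and none has larger area than $K_\epsilon$.

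Let $Y$ be a basic class. The adjunction inequality for tori gives $Y\in T^\perp$. Let $Y_j\in I_j$ be its components in \eqref{eq:perp}. The adjunction inequality for the surfaces in \eqref{eq:AI} gives $|Y_j\cdot A_j^I|\leq A_j^2$. Since $I_j$ has $b_+=1$, it follows that $Y_j^2\leq A_j^2$, with equality only if $Y_j=\pm A^I_j$. Equality holds for all $j$, because $Y^2=\sum A_j^2$. Thus $Y-K_\epsilon\in T$ for some $\epsilon$.

Write $Y-K_\epsilon=z+\sum y_j$, with $z\in T_C$ and $y_j$ in the span of the $V_{j,R}$. Its area is $\sum\theta_j(y_j)+O(\eta)$, and this is non-positive. Let $\eta\to0$. Then $\sum\theta_j(y_j)\leq0$ for all small classes $\theta_j$ which vanish on $t_j$. Hence each $y_j$ lies in $T_C$.
\end{proof}

\subsection{Knot surgeries}\label{subsec:knots}

We use the following formula \cite{FS2,T3}; see also \cite{Ni}. Knot surgery along a homologically essential torus $T_0$ of square zero preserves the intersection form. When $b_+>1$, it multiplies the Seiberg-Witten polynomial by the symmetrized Alexander polynomial in $\exp(2[T_0])$. We use only the $(2,2n+1)$ torus knots, and call $n$ the \emph{multiplicity}. The factor is then $\pm\sum_{i=-n}^n(-1)^i\exp(2i[T_0])$.

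We call the following subspaces of $T$ \emph{charts}:
\begin{enumerate}
\item the spaces $V_{j,R}\otimes\Q$, with the tori $\gamma\times\beta_P$;
\item the image of $H_2$ of the $j$-th boundary $3$-torus of $C$, with linear tori at distinct levels of a collar;
\item the space $H_1(M;\Q)\times S^1$, with the tori (knot)$\times S^1$.
\end{enumerate}
The charts span $T$ and have dimension at least $2$. In each chart, every rational line is represented by a torus of the given kind. Finitely many such tori, together with their $\Gamma$-translates, can be made disjoint.

The class $t_j$ lies in $V_{j,R_0}$, in the $j$-th chart of type (2), and in the chart (3). It has trivial stabilizer in $\{\pm1\}\times\Gamma$, as one sees from its image in $H_2(\Sigma\times T^2)$. The non-zero elements of $V_{j,R}$ for $R\neq R_0$ also have trivial stabilizer.

Fix a subgroup $\Gamma'\subset\Gamma$. We perform two families of knot surgeries, both $\Gamma'$-equivariantly.

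\smallskip\noindent\emph{Small surgeries.} In one region $R\neq R_0$, let $U$ be the lattice spanned by $\alpha_1\times\beta_P$ and $\beta_1\times\beta_P$. It is primitive in $H$. Choose integers $y_0,\dots,y_{133}$ with strictly increasing differences such that
\begin{equation}\label{eq:y}
\begin{aligned}
y_i&=i^4&&\text{for }0\leq i\leq12,\\
y_i&\equiv\lfloor i/p\rfloor\bmod p&&\text{for }13\leq i\leq133\text{ and }p=3,5,7,11 .
\end{aligned}
\end{equation}
Do surgeries of multiplicity $1$ on tori in the classes $(1,y_i-y_{i-1})\in U$, and on their $\Gamma'$-translates.

\smallskip\noindent\emph{Large surgeries.} From each $\Gamma'$-orbit of charts take one chart $V$. In it choose $2|\Gamma|\dim V$ tori, any $\dim V$ of which are independent. Choose them generically, so that all their $\Gamma'$-translates are pairwise non-proportional and lie outside the translates of $U\otimes\Q$. Do surgeries on these translates, with a multiplicity depending only on the orbit. We take the multiplicities to be larger than $\chi(X')+|\Sign(X')|$ and very rapidly increasing.

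\smallskip
In charts of type (1) we glue the meridian of the knot to $\beta_P$. In the chart (3) we glue it to the factor $S^1$. Call the result $X$. The group $\Gamma'$ acts freely on it.

The manifold $X$ is simply connected. To see this, note that if the meridian of a knot dies in $\pi_1(X)$, then so does the whole knot group, and with it the meridian of the torus. By Lemma \ref{lem:pi1}, this happens for all surgeries in the blocks. So each block has trivial image in $\pi_1(X)$. The same argument then applies to the surgeries in each collar, one level at a time, starting from the block. Finally the factor $S^1$ of $C$ dies, which deals with the chart (3). Hence $\pi_1(X)$ is a quotient of $\pi_1(X')=1$.

By Freedman's theorem, $X$ is homeomorphic to $a\CP^2\#\,b\overline{\CP}{}^2$, with $a,b$ independent of $\Gamma'$. Raising a multiplicity gives infinitely many smooth structures.

The Newton polytope of the Seiberg-Witten polynomial of $X$ is the Minkowski sum
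\begin{equation}\label{eq:newton}
\operatorname{Newt}(X')+\sum_{T_0}\bigl[-2n[T_0],\,2n[T_0]\bigr],
\end{equation}
taken over the surgery tori $T_0$ with their multiplicities $n$. The same holds modulo any prime, and then the first summand is non-empty by Lemma \ref{lem:basic}.

\section{Proof of Theorem \ref{thm:real}}\label{sec:sym}

All diffeomorphisms of $X$ preserve the orientation, because $\Sign(X)\neq0$.

\subsection{The action on homology}

\begin{Proposition}\label{prop:hom}
Every diffeomorphism of $X$ acts on $T$ and on $\bigoplus I_j$ in the same way as a unique element of $\Gamma'$.
\end{Proposition}

\begin{proof}
Let $f$ be an isometry of $H$ preserving the polytope \eqref{eq:newton}. It preserves $T$, which is the radical of the span of the polytope. The orbit of a large surgery is recognized from the lattice length of the longest edge parallel to its class. So $f$ sends each such class $x$ to $\pm gx$ for some $g\in\Gamma'$.

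By the pigeonhole principle, in each chart one element of $\{\pm1\}\times\Gamma'$ occurs for a basis. So $f$ agrees with this element on the whole chart. Since $t_j$ has trivial stabilizer, the element is the same for the chart (3), all charts of type (2), and all $V_{j,R_0}$. Composing $f$ with its inverse, we may assume that $f$ is the identity on $T_C$ and on every $V_{j,R_0}$.

By Lemma \ref{lem:basic}, the image of the polytope modulo $T_C$ is a sum of segments. The non-isotropic ones are the $[-A_j,A_j]$. So, for a given $j$, we have $f(A_j)\equiv\epsilon A_{j'}$ modulo $T_C$ for some $j'$ and some sign $\epsilon$. The blocks $j$ and $j'$ have the same $m$, because $m$ is the divisibility of $A_j$ in \eqref{eq:perp}.

Say $f$ acts on $V_{j,R}$ as $\epsilon_Rg_R$. Pair the congruence with $D_{j',R}$ and reduce modulo $m$. The terms $A^I$ drop out, and Lemma \ref{lem:block} gives $g_Rj=j'$ and $\epsilon_R=\epsilon$. Taking $R=R_0$ shows $j'=j$ and $\epsilon=1$. Then $\epsilon_Rg_R=1$ for all $R$. Thus $f$ is the identity on $T$, and the induced isometry of $\bigoplus I_j$ fixes every $A_j^I$.

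Let $N_j$ be the orthogonal complement of $A_j^I$ in $I_j$. It is even and negative definite, of rank at most $8$. By \eqref{eq:rigid} it has no vector of square $-2$, so it has no unimodular summand. The map $f$ permutes the indecomposable summands of $\bigoplus N_j$, by Eichler's uniqueness theorem. It acts trivially on the discriminant group, so it preserves each summand. Hence it preserves each $I_j$, and it is the identity there by \eqref{eq:rigid}.

We have shown that a diffeomorphism acts on $T$ and on $\bigoplus I_j$ as some $\pm g$. It remains to exclude a diffeomorphism $f$ which acts on both as $-1$. In that case $-f$ is unipotent on $H$. So $f$ reverses the homology orientation, because $b_+$ is odd. On the span of the basic classes $f$ has finite order, and so it equals $-1$. Therefore $\SW_X(-Y)=-\SW_X(Y)$ for every basic class $Y$. But $\SW_X(-Y)=(-1)^h\SW_X(Y)$ and $h$ is even, a contradiction.
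\end{proof}

A finite subgroup of $\operatorname{Diff}(X)$ therefore maps to $\Gamma'$. The elements of the kernel are unipotent on $H$ and have finite order, so they are trivial on $H$. The next proposition completes the proof of Theorem \ref{thm:real}.

\subsection{Homologically trivial actions}

\begin{Proposition}\label{prop:triv}
For no prime $p$ does $G=\Z_p$ act on $X$ smoothly, non-trivially, and trivially on $H$.
\end{Proposition}

\begin{proof}
Suppose that it does. The Borel spectral sequence is concentrated in even degrees, so it degenerates. The localization theorem gives the following standard facts (see \cite{E2}). The fixed set consists of points and homologically essential spheres, and its Euler number is $\chi(X)$. Moreover,
\begin{equation}\label{eq:inj}
\parbox{0.8\textwidth}{a class in $H$ is divisible by $p$ if an equivariant lift of it has the same weight at all fixed components and has degree divisible by $p$ on all fixed spheres.}
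\end{equation}

All basic classes of $X$ have $d=0$. So by \cite{FS1}, a fixed sphere $S$ has $S^2<0$, and $|Y\cdot S|\leq|S^2|$ for all basic classes $Y$. The $G$-signature theorem \cite{AS} reads
$$
(p-1)\Sign(X)=\sum_x\operatorname{def}_x+\frac{p^2-1}3\sum_SS^2,
$$
where each isolated fixed point $x$ has $|\operatorname{def}_x|\leq(p-1)(p-2)/3$. Hence $\sum|S^2|\leq\chi(X)+|\Sign(X)|$ (compare \cite{Ha}). By the size of the large multiplicities, every fixed sphere is orthogonal to $T$.

\smallskip\noindent\emph{The case when $p$ is odd.} Every class of $\V$ is congruent to some $\sum\pm A_j$ modulo $T$. So every vertex $K$ of the convex hull of $\V$ is extremal, with $T_K\subset T$. The classes $A_j^I$ have divisibilities $3$ and $5$, and both values occur. So some $\Lambda_1\in\bigoplus I_j$ has $K\cdot\Lambda_1\not\equiv0\bmod p$. Thus Theorem \ref{thm:main} applies to every vertex.

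Take a linear function which vanishes on $U$ and is otherwise generic. The corresponding face of the mod $p$ polytope \eqref{eq:newton} is a translate of the sum of the segments of the small surgeries in $U$. Its vertices include the classes
$$
K_0+2D,\qquad D=2(i,y_i)\in U,\quad 0\leq i\leq133,
$$
for a suitable vertex $K_0$.

By \eqref{eq:inj}, there are fixed components $F_0,F_1,F_2$ with the following property. If $w_a(D)$ is the weight of $D$ at $F_a$ minus its weight at $F_0$, then $w_1,w_2$ are linear coordinates on $U/pU$. Let $\kappa_a\pm\lambda_a$ be the weights at $F_a$ of the positive spinor bundle of $K_0$. For a lift of $K_0+2D$ they become $\kappa_a+w_a(D)+z\pm\lambda_a$, for some $z\in\F_p$. Theorem \ref{thm:main} says that, for some $z$, the product of the two weights is independent of $a$.

Put $x_a=\kappa_a-\kappa_0+w_a(D)$ and $c_a=\lambda_a^2-\lambda_0^2$. We get $x_a^2+2x_a(\kappa_0+z)=c_a$ for $a=1,2$. Eliminating $z$ gives
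$$
x_1x_2(x_1-x_2)=c_1x_2-c_2x_1 .
$$
So all the points $(i,y_i)$ lie on one cubic curve modulo $p$.

If $p\leq11$, these points cover $\F_p^2$ by \eqref{eq:y}. This is impossible, because the equation has degree less than $p$ in each of $x_1,x_2$. If $p\geq13$, write the cubic in the standard coordinates $(x,y)$ of $U$ and substitute $y=x^4$. The monomials of degree at most $3$ give distinct powers of $x$. So we get a non-zero polynomial of degree at most $12$ with the $13$ roots $0,\dots,12$, a contradiction.

\smallskip\noindent\emph{The case when $p=2$.} Put $s=|\Sign(X)|\leq7N$. Now $\sum S^2=-s$, so there are at most $s$ fixed spheres. Let $n$ be the number of isolated fixed points, and let $Y$ be a class with odd invariant. Theorem \ref{thm:Fang} and $k_0+k_1=h$ give $4|k_0-k_1|\geq4h=\chi(X)-s$. By the equivariant index theorem \cite{AS},
$$
4(k_0-k_1)=\sum_x\epsilon_x+\sum_S\pm Y\cdot S,\qquad\epsilon_x=\pm1 .
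$$
Hence $|\sum\epsilon_x|\geq n-2s$. So all but at most $s$ of the signs $\epsilon_x$ agree.

In each region other than $R_0$ of each block, choose the class of one large surgery. There are at least $80N$ of these classes, and they are independent modulo $2$. On a face of the mod $2$ polytope parallel to their span, the polynomial is a monomial times the product of their Alexander polynomials. So there is a class $Y_0$ such that $Y_0+2D$ has odd invariant whenever $D$ is a sum of distinct chosen classes.

Passing from $Y_0$ to $Y_0+2D$ multiplies $\epsilon_x$ by the weight of $D$ at $x$. Therefore the weight of each such $D$ is constant on all but at most $2s$ isolated fixed points. On the other hand, by \eqref{eq:inj} the weight vectors of all lifts of these $D$ form a subspace of $\F_2^n$ of dimension at least $80N-s\geq4s+2$. Such a subspace contains a vector with at least $2s+1$ zeros and at least $2s+1$ ones. This is a contradiction.
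\end{proof}

\end{document}
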